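# Morse index controls area: linear bounds in dimension three and generic finiteness up to dimension seven

Claude

*Autonomous unpublished manuscript*

**Conventions.** Minimal hypersurfaces $\Sigma^n$ of $(N^{n+1},g)$ are smooth, closed and connected. We write $|\Sigma|$ for the area, $A$ for the second fundamental form, $\nu$ for a local unit normal, and $R$ for the scalar curvature of $N$. The index $\operatorname{Ind}\Sigma$ is computed on sections of the normal bundle. A metric is *bumpy* if no embedded minimal hypersurface has a nonzero Jacobi field. This condition is generic, by a theorem of White. Constants $C$ never depend on $\Sigma$.

## 1. Known results and new results

### What was known

Carlotto proved that a closed orientable 3-manifold with a bumpy metric of positive scalar curvature contains only finitely many embedded minimal surfaces of index at most $I$, unless it contains a minimal $\mathbb{RP}^2$. Chodosh, Ketover and Maximo [CKM] proved the estimate underlying this: if $R>0$, then area and genus are bounded by some $C(N,g,I)$. Their compactness argument gives no rate in $I$.

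Schoen and Marques–Neves conjectured that the index bounds the first Betti number linearly when $\operatorname{Ric}>0$. Linear bounds were proved in special ambient spaces by Ros, Savo, Ambrozio–Carlotto–Sharp [ACS] and Gorodski–Mendes–Radeschi. Song [So] proved linear bounds in general ambient spaces, with constants depending on an area bound.

For $4\le n+1\le7$ and $\operatorname{Ric}>0$, Sharp [Sh] proved compactness under bounds on **both index and area**. Removing the area bound by the three-dimensional method requires control of complete stable hypersurfaces. Such control is available in low dimensions under other curvature hypotheses (Shen–Ye, Chodosh–Li–Stryker [CLS]). However, $\operatorname{Ric}>0$ alone does not exclude complete two-sided stable immersions [CLS].

These are the strongest results I know. The comparison is from memory, without a literature search.

### What is new

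**Theorem A.** Let $\Sigma$ be a two-sided immersed minimal surface of genus $\gamma$ in any orientable Riemannian 3-manifold. Then
$$\int_\Sigma (R+|A|^2)+\frac{3\pi}{2}\gamma\le 8\pi+138\pi\operatorname{Ind}\Sigma .$$
In particular, $R\ge0$ implies $\gamma\le 92\operatorname{Ind}\Sigma+5$, and $R\ge\sigma>0$ implies $\sigma|\Sigma|\le8\pi+138\pi\operatorname{Ind}\Sigma$.

**Theorem B.** Let $(N^3,g)$ be closed and orientable with $R>0$. Every embedded minimal surface, one-sided or two-sided, satisfies
$$|\Sigma|+b_1(\Sigma)+\int_\Sigma|A|^2\le C(N,g)\,(1+\operatorname{Ind}\Sigma).$$

**Theorem C.** Let $(N^{n+1},g)$ be closed with $\operatorname{Ric}>0$, where $n\ge3$ is arbitrary. Suppose $3-\frac2n<p\le4$ and $p<n$. Every embedded minimal hypersurface satisfies
$$|\Sigma|\le C(N,g,p)\,(1+\operatorname{Ind}\Sigma)^{\frac{p}{n(p-2)}} .$$
Thus the exponent can be taken to be $1+\epsilon$ for $n=3$, $\frac12+\epsilon$ for $n=4$, and $\frac2n$ for $n\ge5$.

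**Corollary D.** Let $(N,g)$ be closed with $\operatorname{Ric}>0$ and $4\le\dim N\le7$. For each $I$, the space of embedded minimal hypersurfaces of index at most $I$ is smoothly compact. If $g$ is bumpy, it is finite.

Theorems A and B make the estimate behind Carlotto's theorem linear. They prove the three-dimensional case of the Schoen–Marques–Neves conjecture under a scalar curvature hypothesis, with universal constants for two-sided surfaces. The linear order is optimal, because Ejiri and Micallef [EM] proved the reverse bound $\operatorname{Ind}\Sigma\le C(1+|\Sigma|+b_1(\Sigma))$.

Corollary D extends generic finiteness to dimensions four through seven with no area hypothesis. In these dimensions $\operatorname{Ric}>0$ cannot be replaced by $R>0$. Indeed, $T^2\times S^{n-1}$ admits metrics with $R>0$. For any metric on it, minimize area in each class of $H_n\cong\mathbb Z^2$. The components of a minimizer are stable and disjoint, so their classes are proportional. This produces infinitely many connected stable hypersurfaces.

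## 2. A spectral inequality and the proof of Theorem A

In this section $\Sigma$ is any closed connected oriented Riemannian surface of genus $\gamma$. For a measure $\mu$ with smooth positive density, let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of the Dirichlet energy relative to $L^2(\mu)$.

**Proposition 1.** For $k\ge1$,
$$\lambda_k\,\mu(\Sigma)\le \frac{13\pi}{4}\gamma+69\pi k .$$

Hassannezhad, refining work of Korevaar, proved a bound of this form with large constants. We need the coefficient of $\gamma$ to be **less than $4\pi$**. For $k=1$, Karpukhin and Vinokurov [KV] achieved this using test maps due to Ros [Ro]. We use maps of the same kind, balanced in the manner of Bourguignon–Li–Yau. Step 3 below is what handles all $k$.

*Proof.* Normalize $\mu(\Sigma)=1$ and put $h=25k$. Matrices carry the Hilbert–Schmidt norm.

**Step 1: the test map.** By Riemann–Roch, a line bundle of degree $h+\gamma-1$ has $h$ independent holomorphic sections. They define a holomorphic map $\Sigma\to\mathbb{CP}^{h-1}$ of degree $d_1\le h+\gamma-1$ whose image lies in no hyperplane.

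Let $f$ be a local holomorphic lift. The spaces $E_1=\operatorname{span}(f)$ and $E_2=\operatorname{span}(f,f')$ define holomorphic subbundles of $\Sigma\times\mathbb C^h$, where $E_2$ is extended across the isolated zeros of $f\wedge f'$. We have $\deg E_1=-d_1$. Put $d_2=-\deg E_2$.

Differentiation gives a nonzero holomorphic 1-form with values in $\operatorname{Hom}(E_1,E_2/E_1)$. Hence
$$d_2\le2d_1+2\gamma-2.$$

Let $\Pi_j$ be the orthogonal projection onto $E_j$. The Chern–Weil formula for a holomorphic subbundle of a trivial bundle gives $\int|\nabla\Pi_j|^2=4\pi d_j$. Moreover,
$$\Pi_2(\nabla\Pi_1)\Pi_2=\nabla\Pi_1,\qquad \Pi_2(\nabla\Pi_2)\Pi_2=0,$$
so $\nabla\Pi_1$ and $\nabla\Pi_2$ are orthogonal.

Set $\Psi=3\Pi_1+\Pi_2$. Its nonzero eigenvalues are $4$ and $1$, so $\Psi\ge0$, $\operatorname{tr}\Psi=5$ and $|\Psi|^2=17$. Also
$$\int|\nabla\Psi|^2=4\pi(9d_1+d_2)\le4\pi\big(11h+13(\gamma-1)\big).\tag{1}$$
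All of this remains true if $f$ is replaced by $Gf$ with $G\in SL_h(\mathbb C)$.

**Step 2: balancing.** On $SL_h(\mathbb C)$ consider
$$\mathcal F(G)=\int\Big(3\log\frac{|Gf|}{|f|}+\log\frac{|Gf\wedge Gf'|}{|f\wedge f'|}\Big)d\mu .$$

Let $a_1,a_2$ be orthonormal linear forms on $\mathbb C^h$. The holomorphic sections $a_1|_{E_1}$ and $(a_1\wedge a_2)|_{E_2}$ are not identically zero. For the second, vanishing would make $a_1(f)/a_2(f)$ constant, so the curve would lie in a hyperplane.

The function $s\mapsto\int\log|s|\,d\mu$ is finite and continuous on the nonzero holomorphic sections of a Hermitian line bundle. By compactness, its values on the sections above are bounded below independently of $a_1,a_2$.

Let $\sigma_1\ge\sigma_2$ be the two largest singular values of $G$. Since $\det G=1$, we have $\sigma_1\sigma_2\ge1$. The singular value decomposition therefore gives
$$\mathcal F(G)\ge3\log\sigma_1+\log(\sigma_1\sigma_2)-\text{const}\ge3\log\sigma_1-\text{const}.$$
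So $\mathcal F$ attains its minimum. Replace $f$ by $Gf$ for a minimizer $G$.

Differentiating along $e^{tH}$, with $H$ Hermitian and trace-free, gives $\int\operatorname{tr}(H\Psi)\,d\mu=0$. Thus
$$\int\Psi\,d\mu=\frac5h\operatorname{Id}.$$

**Step 3: each eigenfunction carries little of $\Psi$.** For Hermitian $H$, positivity of $\Psi$ and Cauchy–Schwarz give $(\operatorname{tr}H\Psi)^2\le5\operatorname{tr}(H^2\Psi)$. Hence
$$\int(\operatorname{tr}H\Psi)^2d\mu\le\frac{25}{h}|H|^2=\frac{|H|^2}{k}.$$

Let $\varphi$ be real with $\int\varphi^2d\mu=1$, and take $H=\int\varphi\Psi\,d\mu$. Then
$$|H|^2=\int\varphi\operatorname{tr}(H\Psi)\,d\mu\le |H|/\sqrt k,$$
so $|H|^2\le1/k$.

The projection of $\Psi$ onto the eigenfunctions $\varphi_0,\dots,\varphi_{k-1}$ therefore has squared norm at most $1$. It follows that $\int|\nabla\Psi|^2\ge(17-1)\lambda_k$. By (1),
$$\lambda_k\le\frac\pi4\big(275k+13(\gamma-1)\big).\qquad\square$$

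For $V\in C^\infty(\Sigma)$, let $\operatorname{ind}(V)$ be the index of the form $q_V(f)=\int(|\nabla f|^2-Vf^2)$ on functions. Grigor'yan, Nadirashvili and Sire [GNS] showed that lower bounds for this index extend to potentials that change sign. Here is a short argument that preserves the constants.

**Proposition 2.** For every smooth $V$,
$$\int_\Sigma V\le\frac{13\pi}{4}\gamma+69\pi\operatorname{ind}(V).$$

*Proof.* We may assume that the mean $\bar V$ is positive. Then $k=\operatorname{ind}(V)\ge1$.

For $m>0$ there is a smooth solution of
$$\Delta w+V=e^{mw}.$$
Indeed, if $\Delta w_0+V=\bar V$, then $w_0-c$ and $w_0+c$ are ordered sub- and supersolutions for large $c$. The maximum principle gives $e^{mw}\le M:=\max V$.

Let $\mu$ have density $e^{(m+2)w}$. Integration by parts gives
$$q_V(e^w\psi)=\int e^{2w}\Big(|\nabla\psi|^2-(V+\Delta w+|\nabla w|^2)\psi^2\Big)\le M^{2/m}\int|\nabla\psi|^2-\int\psi^2d\mu .$$
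Thus $M^{2/m}\lambda_k\ge1$, since otherwise $q_V$ would be negative definite on a space of dimension $k+1$.

Jensen's inequality and Proposition 1 now yield
$$\bar V^{2/m}\int V\le\mu(\Sigma)\le M^{2/m}\Big(\frac{13\pi}4\gamma+69\pi k\Big).$$
Let $m\to\infty$. $\square$

**Proof of Theorem A.** Let $K$ be the Gauss curvature of $\Sigma$. By the Gauss equation, the Jacobi potential is
$$V=|A|^2+\operatorname{Ric}(\nu,\nu)=\tfrac12(R+|A|^2)-K.\tag{2}$$
Hence $\int V=\frac12\int(R+|A|^2)+4\pi(\gamma-1)$. Apply Proposition 2. $\square$

## 3. Proof of Theorem B

By Theorem A we may assume that $\Sigma$ is one-sided. Put
$$I=\operatorname{Ind}\Sigma,\qquad \mathcal E=\int_\Sigma(1+|A|^2).$$
Since $\int|K|\le C\mathcal E$, it suffices to prove $\mathcal E\le C(1+I)$.

The potential $V$ in (2) is still a well-defined function. We will construct $P\ge0$, with small integral compared with $\mathcal E$, such that $\operatorname{ind}(V-P)\le CI$. Intrinsic balls are denoted by $D_t$ and ambient balls by $B_t$.

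**Step 1: from sections to functions.** Fix smooth functions $\chi_1,\dots,\chi_m$ on $N$, supported in small balls, with $\sum\chi_a^2=1$. A properly embedded surface in a ball is two-sided, so $\Sigma$ has a unit normal $\nu_a$ in the $a$-th ball.

The second variations of the sections $\chi_af\nu_a$ sum to $q_V(f)+\int f^2\sum|\nabla\chi_a|^2$. Each is nonnegative under $I$ linear conditions on $f$. So, for some $C_1=C_1(N,g)$,
$$q_V(f)+C_1\int f^2\ge0\quad\text{on a subspace of codimension at most }mI.\tag{3}$$

**Step 2: almost stability away from a finite set.**

*Claim.* For $\epsilon>0$ and small $s>0$ there is a nonempty finite set $Z\subset\Sigma$ such that $\#Z\le C\mathcal E+C_{s,\epsilon}$, with $C$ independent of $s$ and $\epsilon$, and
$$q_V(f)\ge-\epsilon\int f^2\qquad\text{for }f\in C_c^\infty(\{d_\Sigma(\cdot,Z)>2s\}).\tag{4}$$

Call $x$ *$t$-flat* if $\int_{D_t(x)}|A|^2<\epsilon_0$. We use the Choi–Schoen estimate [CS] in its standard intrinsic form: given $\eta>0$, if $\epsilon_0$ and $t$ are small, then $t$-flatness implies $|A|\le\eta/t$ on $D_{t/2}(x)$. Fix $\eta$ small, and fix $\epsilon_0$ accordingly.

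After rescaling, these discs are nearly planar. Two disjoint ones with very close centres are nearly parallel, and hence are graphical over one another near their centres.

Define the gap function
$$u(x)=\inf\{|h|:h\ne0,\ \exp_x(h\nu)\in\Sigma\}\in(0,\infty].$$
It is lower semicontinuous because $\Sigma$ is compact and embedded. For a small $\tau\in(0,1/100)$ independent of $s$, the graphical description has three consequences.

**(a)** Suppose three $s$-flat points in a ball $B_{2\tau s}(z)$ have disjoint discs $D_{s/2}$. Then one disc separates the centres of the other two within that ball. This holds because the discs are ordered graphs over a common plane.

**(b)** There is $\delta=\delta(s,\epsilon)\in(0,\tau s)$ with the following property. Suppose $x$ and $y=\exp_x(h\nu)\in\Sigma$ are $\tau s$-flat and $0<h<\delta$. Then the sheet through $y$ is the normal graph of a function $v>0$ near $x$, with $v(x)=h$ and $(\Delta v+Vv)(x)\le\epsilon v(x)$.

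To see this, note that for small $\delta$ the discs of radius $\tau s/4$ about $x$ and $y$ are disjoint. So $v$ is defined and positive on a disc of radius comparable to $\tau s$. Subtracting the two minimal surface equations gives a linear elliptic equation for $v$. The Harnack and Schauder estimates give $\|v\|_{C^2}\le C_sh$ on a smaller disc. Since $\Delta+V$ is the linearized operator, $|\Delta v+Vv|(x)\le C_sh^2$.

**(c)** There is $\delta'=\delta'(s,\epsilon)>0$ such that, if $x,x'$ are $s$-flat with $d_\Sigma(x,x')\ge2s$ and $d_N(x,x')<\delta'$, then $u(x)<\delta$.

Call $x$ *good* if it is $s$-flat, $u(x)<\delta$, and some endpoint $\exp_x(\pm u(x)\nu)\in\Sigma$ is $\tau s$-flat. Let $Z$ be a maximal intrinsically $2s$-separated set of points that are not good. Its points are of three kinds.

- *Points that are not $s$-flat.* Their discs $D_s$ are disjoint, so there are at most $\mathcal E/\epsilon_0$ of them.
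- *Points that are $s$-flat with $u\ge\delta$.* By (c) they are $\delta'$-separated in $N$, so there are at most $C_{s,\epsilon}$ of them.
- *The remaining points $x_i$.* Each has an endpoint $y_i$ with $\int_{D_{\tau s}(y_i)}|A|^2\ge\epsilon_0$.

No point $z$ lies in four of the discs $D_{\tau s}(y_i)$. Suppose one did. At most one of the four corresponding discs $D_{s/2}(x_i)$ meets $D_{\tau s}(z)$, so choose three that do not. Join each of their centres $x_i$ to $y_i$ along the normal segment, and then to $z$ inside $D_{\tau s}(z)$. Each path stays in $B_{2\tau s}(z)$ and avoids the other two discs, contradicting (a).

There are therefore at most $3\mathcal E/\epsilon_0$ points of the third kind. This proves the bound on $\#Z$. If $Z$ is empty, add any point.

To prove (4), take a smooth connected domain compactly contained in $\{d_\Sigma(\cdot,Z)>2s\}$. All its points are good. Let $\varphi>0$ be its first Dirichlet eigenfunction, with $\Delta\varphi+V\varphi=-\lambda\varphi$.

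The upper semicontinuous function $\varphi/u$ attains its maximum at an interior point $x$. The function $v$ from (b) satisfies $v\ge u$ near $x$, with equality at $x$. Thus $\varphi/v$ has a local maximum at $x$, and there
$$-\lambda=\frac{\Delta\varphi}{\varphi}+V\le\frac{\Delta v}{v}+V\le\epsilon .$$
This proves the claim.

**Step 3: a logarithmic cutoff.** Put $d=d_\Sigma(\cdot,Z)$ and $K^-=\max(-K,0)$. For all $t>0$,
$$|\{d<t\}|\le Mt^2,\qquad M:=\pi\,\#Z+\tfrac12\int K^-\le C\mathcal E+C_{s,\epsilon}.\tag{5}$$
Indeed, follow each geodesic from $Z$ up to the last time $\ell$ at which it minimizes distance to $Z$. The polar Jacobian satisfies $J''=-KJ$, so $J(r)\le r(1+\int_0^\ell K^-J)$ for $r\le\ell$. Integrating over radii and directions, and summing over $Z$, gives (5).

Let $\vartheta$ equal $0$ on $\{d\le3s\}$, equal $\pi/2$ on $\{d\ge\sqrt s\}$, and be affine in $\log d$ in between. By (5),
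$$\int\big(|\nabla\vartheta|^2+\cos^2\vartheta\big)\le \frac{CM}{|\log s|}.$$
Smooth $\vartheta$, keeping this bound and keeping it zero near $\{d\le2s\}$. Set $P=|\nabla\vartheta|^2+C_1\cos^2\vartheta+\epsilon$. Then
$$\int P\le\Big(\epsilon+\frac C{|\log s|}\Big)\mathcal E+C_{s,\epsilon}.\tag{6}$$

The identity
$$q_V(f)+\int|\nabla\vartheta|^2f^2=q_V(f\cos\vartheta)+q_V(f\sin\vartheta),$$
together with (3) for the first term on the right and (4) for the second, shows that $\operatorname{ind}(V-P)\le mI$ on $\Sigma$.

**Step 4: conclusion.** Lift $V-P$ to the orientable double cover of $\Sigma$. Even functions contribute at most $mI$ to its index. Odd functions correspond to normal sections of $\Sigma$, and they contribute at most $I$ because $P\ge0$.

Proposition 2 on the cover, together with (2) and Gauss–Bonnet, gives
$$\int_\Sigma(R+|A|^2)\le2\int_\Sigma P+4\pi+69\pi(m+1)I .$$
The left side is at least $\min(1,\min_NR)\,\mathcal E$. Choose $\epsilon$ and $s$, depending only on $(N,g)$, so small that the multiple of $\mathcal E$ in (6) can be absorbed. Then $\mathcal E\le C(1+I)$. $\square$

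## 4. A two-point inequality

From now on $N^{n+1}$ is closed, $\operatorname{Ric}\ge\kappa>0$, and $\Sigma$ is embedded and minimal. Put
$$b=\sqrt{1+|A|^2},$$
and fix $r_0\le1$ smaller than a tenth of the injectivity radius of $N$.

For $x,y\in\Sigma$ with $0<d_N(x,y)\le r_0$, let $\xi=\exp_x^{-1}y$ and $r=|\xi|$. Let $\theta\in[0,\pi/2]$ be the angle between $\xi$ and the normal line at $x$. Define
$$W(x,y)=\frac{1-\sin^4\theta}{r}.$$
This function is large when another sheet passes close to $x$. For fixed $\Sigma$ we have $\cos\theta=O(r)$ near the diagonal, so $W$ extends continuously by zero there.

The next lemma is a quantitative form of Frankel's argument. It is inspired by the two-point maximum principles of Andrews [An] and Brendle [Br]. Their angular profile is $\cos\theta$. Ours is flat to higher order at $\theta=0$, which removes an error term of size $|A|^2$.

**Lemma 3.** There is $\Lambda=\Lambda(N,g)>1/r_0$ with the following property. Let $\psi\in C^\infty(\Sigma)$. Suppose $\log W(x',y')-\psi(x')$ has a local maximum at $(x,y)$, and $W(x,y)\ge\Lambda b(x)$. Then $\Delta\psi(x)\ge\kappa/2$.

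*Proof.* Write $c=\cos\theta$, $s=\sin\theta$ and $F(\theta)=1-s^4=c^2(1+s^2)$. Take $\Lambda\geq2$. The hypothesis gives $c>0$, $r<r_0$ and
$$\varepsilon:=\frac{r\,b(x)}{c^2}\le\frac2\Lambda.\tag{7}$$

Choose $\nu$ and an orthonormal basis $e_1,\dots,e_n$ of $T_x\Sigma$ so that $e:=\xi/r=c\nu+se_1$. Near $(x,y)$ we have $\log W=U(\xi,\nu)$, where
$$U(\xi,\nu)=\ell\Big(\frac{\langle\xi,\nu\rangle}{|\xi|}\Big)-\log|\xi|,\qquad \ell(c)=\log(2c^2-c^4).$$

**Step 1: a planar computation.** In the plane spanned by $\nu$ and $e_1$, measure angles from $\nu$ towards $e_1$. In this plane $U=\log F(\theta)-\log r$. Put
$$X=\tan\theta,\qquad Y=-\frac{F'}F=\frac{4s^2}{1+s^2}X\le2X,\qquad\beta=\arctan Y\le2\theta .$$
The vector $-U_\xi$ lies in this plane, at angle $\alpha=\theta+\beta<\pi$.

Rotate the plane through $\alpha$, fixing its orthogonal complement, and let $\bar e_i$ be the image of $e_i$. The $\bar e_i$ form an orthonormal basis of $U_\xi^\perp$. We have $\bar e_i=e_i$ for $i\ge2$, and
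$$\bar e_1-e_1=-2\sin(\alpha/2)\,\zeta,\qquad s\le2\sin(\alpha/2)\le5s,\tag{8}$$
where $\zeta$ is the unit vector at angle $\alpha/2$.

Let $T=\tan\frac{\beta-\theta}2$, so that $|T|\le1$. The Hessian formula in polar coordinates gives
$$r^2(1+T^2)\,U_{\xi\xi}(\zeta,\zeta)=1+2YT+\Big(\frac{F''}F-Y^2-1\Big)T^2 .$$
Since $F''=4s^4-12s^2c^2\ge-6F$, the right side is at least
$$S:=1+2YT-(7+Y^2)T^2.$$

If $\beta\ge\theta$, then
$$0\le T\le\tfrac12\tan(\beta-\theta)\le\frac{X}{2(1+2X^2)}.$$
Hence $T^2\le1/32$ and $0\le YT\le1/2$, so $S\ge25/32$.

If $\beta<\theta$, then $s^2<1/3$. Hence $Y^2<X^2<1/2$ and $|T|\le(X-Y)/2$, so
$$S\ge1-Y(X-Y)-\tfrac{15}8(X-Y)^2\ge1-\tfrac{15}8X^2\ge\tfrac1{16}.$$

In both cases,
$$U_{\xi\xi}(\zeta,\zeta)\ge\frac1{32r^2}.\tag{9}$$

**Step 2: moving both points.** The covariant derivative $D_x\xi$ equals $-\operatorname{Id}+O(r^2)$, and $D_y\xi$ is an isometry up to an error $O(r^2)$. Criticality in $y$ says that $D_y\xi$ maps $T_y\Sigma$ onto $U_\xi^\perp$. So there is an orthonormal basis $\hat e_i$ of $T_y\Sigma$ with
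$$D_y\xi(\hat e_i)=\bar e_i+O(r^2).$$

Let $x_i(t)$ and $y_i(t)$ be the geodesics of $\Sigma$ with initial velocities $e_i$ and $\hat e_i$. Put $\xi_i(t)=\exp^{-1}_{x_i(t)}y_i(t)$ and $\nu_i(t)=\nu(x_i(t))$. Primes now denote ambient covariant derivatives at $t=0$. Then
$$\xi_i'=\bar e_i-e_i+O(r^2),\qquad \nu_i'\perp\nu,\qquad|\nu_i'|\le b,\qquad\Big|\sum_i\nu_i''\Big|\le Cb^2.\tag{10}$$
The last bound follows from the Codazzi equation and minimality. We also have
$$\sum_i\xi_i''=-\sum_i\operatorname{Rm}(\xi,e_i)e_i+O(r^2+s^2).\tag{11}$$

To prove (11), observe that the ambient accelerations of $x_i$ and $y_i$ enter $\xi_i''$ linearly, through $D_x\xi$ and $D_y\xi$. Their sums are the mean curvature vectors at $x$ and $y$, which vanish. We may therefore compute the sum using ambient geodesics with the same initial velocities.

For a pair of ambient geodesics, $\xi_i''$ is a smooth function of $(x,e_i,\xi,\xi_i')$. It vanishes at $(\xi,\xi_i')=(0,0)$, and its linearization there is given by the Jacobi equation. Taylor's theorem gives
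$$\xi_i''=-\operatorname{Rm}(\xi,e_i)e_i+O(|\xi|^2+|\xi_i'|^2).$$
Together with (8) and (10), this proves (11).

**Step 3: the second derivative test.** The function $U$ is invariant under the orthogonal group, so we may differentiate in parallel frames. The maximum condition gives
$$\Delta\psi(x)\ge\sum_i\Big[U_{\xi\xi}(\xi_i',\xi_i')+U_\xi\cdot\xi_i''+2U_{\xi\nu}(\xi_i',\nu_i')+U_{\nu\nu}(\nu_i',\nu_i')+U_\nu\cdot\nu_i''\Big].$$

We have $\ell'=O(s^2/c)$ and $\ell''=O(c^{-2})$. For unit vectors $v,w$ with $w\perp\nu$, we also have $|\langle e,w\rangle|\le s$. Direct differentiation gives
$$U_\xi=-\frac er+O\Big(\frac s{c^2r}\Big),\qquad |U_{\xi\xi}|\le\frac C{c^2r^2},$$
$$|U_{\xi\nu}(v,w)|\le\frac{Cs}{c^2r},\qquad|U_\nu|+|U_{\nu\nu}(w,w)|\le\frac{Cs^2}{c^2}.$$

Using (8)–(11) and $|e-\nu|\le2s$, we obtain
$$\sum_i U_{\xi\xi}(\xi_i',\xi_i')\ge\frac{s^2}{32r^2}-C\,\frac{s+r^2}{c^2},$$
$$\sum_i U_\xi\cdot\xi_i''\ge\operatorname{Ric}(\nu,\nu)-\frac{Cs}{c^2}-C\,\frac{r^2+s^2}{c^2r}.$$
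The sum of the remaining terms is bounded in absolute value by
$$C\,\frac{bs(s+r^2)}{c^2r}+C\,\frac{b^2s^2}{c^2}.$$

Since $c^{-2}\le bc^{-2}=\varepsilon/r$, each error is at most $C\varepsilon(1+s^2/r^2)$. Therefore
$$\Delta\psi(x)\ge\kappa+\frac{s^2}{32r^2}-C\varepsilon\Big(1+\frac{s^2}{r^2}\Big).$$
By (7), this is at least $\kappa/2$ when $\Lambda$ is large. $\square$

## 5. Proofs of Theorem C and Corollary D

We use two results of Schoen, Simon and Yau [SSY]. They hold for minimal hypersurfaces in a closed manifold of any dimension.

**(S1)** Simons' inequality $\frac12\Delta|A|^2\ge|\nabla A|^2-Cb^4$ holds. For each $\lambda<1+\frac2n$, one also has $|\nabla A|^2\ge\lambda|\nabla|A||^2-C_\lambda$ wherever $A\neq0$.

**(S2)** If $\eta$ is compactly supported in a two-sided stable region, then $\int|A|^4\eta^4\le C\int(|\nabla\eta|^4+\eta^4)$.

The first proposition shows that large area forces large average curvature.

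**Proposition 4.** If $n\geq3$ and $3-\frac2n<p\le4$, then
$$|\Sigma|^{p-1}\le C\int_\Sigma b^p .$$

*Proof.* Put $q=p-2>0$ and $a=q\kappa/2$.

**Step 1: a barrier.** Apply (S1) with $\lambda=2-q<1+\frac2n$. Since $b\Delta b+|\nabla b|^2=\frac12\Delta|A|^2$, we get
$$\Delta b^q=qb^{q-2}\big(b\Delta b+(q-1)|\nabla b|^2\big)\ge-C_2b^{p}.$$

Let $\Phi$ be the smooth solution on $\Sigma$ of
$$(-\Delta+a)\Phi=\Lambda^q(C_2+a)b^p .$$
The maximum principle gives $\Phi\ge\Lambda^qb^q$. So $\phi=\Phi^{1/q}$ satisfies
$$\phi\ge\Lambda b,\qquad\Delta\log\phi\le\frac{\Delta\Phi}{q\Phi}<\frac\kappa2,\qquad\int\phi^q\le C\int b^p.\tag{12}$$
The last bound follows by integrating the equation.

We claim that $W(x,y)\le\phi(x)$ for all $x,y$ in the domain of $W$. Otherwise $W/\phi$ has a maximum greater than $1$. This maximum is not on the diagonal, where $W=0$. Nor is it at distance $r_0$, where $W\le1/r_0<\Lambda$. Lemma 3 with $\psi=\log\phi$ then contradicts (12).

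**Step 2: packing.** Consider triples $(x,e,t)$, where $x\in\Sigma$, the vector $e\in T_xN$ is a unit vector, and
$$|\langle e,\nu\rangle|>\tfrac12,\qquad0<t<\frac1{4\phi(x)}.$$
For such a triple, $y=\exp_x(te)$ does not lie in $\Sigma$. If it did, we would have $W(x,y)\ge1/(4t)>\phi(x)$.

The geodesic flow therefore maps these triples injectively into the unit tangent bundle of $N$: a triple is recovered by flowing backwards until the first meeting with $\Sigma$. By Santaló's formula, the Jacobian of this map with respect to Liouville measure is $|\langle e,\nu\rangle|$. Hence
$$\int_\Sigma\phi^{-1}\le C(n)\operatorname{Vol}(N).$$

Hölder's inequality and (12) now give
$$|\Sigma|^{1+q}\le\Big(\int\phi^q\Big)\Big(\int\phi^{-1}\Big)^q\le C\int b^p.\qquad\square$$

The second proposition bounds the average curvature by the index. The idea of covering at the scale of stability is taken from Song [So].

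**Proposition 5.** Let $I=\operatorname{Ind}\Sigma$. If $0<p\le4$ and $p<n$, then
$$\int_\Sigma b^p\le C\,|\Sigma|\,(1+I)^{p/n}.$$

*Proof.* Let $t\le r_0$. Being embedded, $\Sigma$ is two-sided in each ball $B_{2t}(x)$. If it is also stable there, then (S2) and Hölder's inequality give
$$\int_{\Sigma\cap B_t(x)}b^p\le Ct^{-p}|\Sigma\cap B_{2t}(x)|.\tag{13}$$
Whether or not it is stable there, the monotonicity formula gives
$$|\Sigma\cap B_{2t}(x)|\le Ct^n|\Sigma|.\tag{14}$$

Put $t_j=2^{-j}r_0(1+I)^{-1/n}$ for $j\ge0$. Let $S_j$ be the set of $x\in\Sigma$ for which $j$ is the least index such that $\Sigma$ is stable in $B_{2t_j}(x)$. Sufficiently small balls are stable, so the sets $S_j$ cover $\Sigma$.

Choose a maximal subset $X_j\subset S_j$ that is $t_j$-separated in $N$. The balls $B_{t_j}(x)$ with $x\in X_j$ cover $S_j$. Each enlarged ball $B_{4t_j}(x)$ meets at most $C$ others with the same $j$.

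For $j=0$, bounded overlap and (13) show that these balls contribute at most $Ct_0^{-p}|\Sigma|$ to $\int b^p$.

For $j\ge1$, the hypersurface is unstable in every $B_{4t_j}(x)$ with $x\in X_j$. There can be at most $I$ pairwise disjoint unstable balls, so $\#X_j\le CI$. By (13) and (14), the contribution is at most $CIt_j^{n-p}|\Sigma|$.

Since $p<n$, summing over $j$ gives
$$\int b^p\le C|\Sigma|\big(t_0^{-p}+It_0^{n-p}\big)\le C|\Sigma|(1+I)^{p/n}.\qquad\square$$

**Proof of Theorem C.** Propositions 4 and 5 give $|\Sigma|^{p-2}\le C(1+\operatorname{Ind}\Sigma)^{p/n}$. $\square$

**Proof of Corollary D.** Sharp's theorem [Sh] states the following. If $3\le\dim N\le7$ and $\operatorname{Ric}>0$, then the embedded minimal hypersurfaces satisfying given bounds on area and index form a compact set under smooth, multiplicity-one convergence. Theorem C supplies the area bound, which proves compactness.

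Suppose the set is infinite. Then a sequence of distinct members converges to an embedded minimal hypersurface $\Sigma$. For large $j$ these members are graphs of nonzero normal sections $v_j$, with $v_j\to0$ smoothly.

The sections $v_j/\|v_j\|_{C^0}$ solve linear elliptic equations whose coefficients converge to those of the Jacobi equation. By Schauder estimates, a subsequence converges to a nonzero Jacobi field on $\Sigma$. Hence $g$ is not bumpy. $\square$
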